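\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\LL{\mathcal{L}}
\def\HH{\mathcal{H}}
\def\G{\mathcal{G}}
\def\hh{\mathfrak{h}}
\def\bb{\mathfrak{b}}
\def\one{\mathbf{1}}
\def\Var{\mathrm{Var}}

\begin{document}
\title{\bf Fluctuations of the two-dimensional polynuclear growth model with an external source on a wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional polynuclear growth model with triangular islands when one side of the droplet carries an external source. No exact solution of this model is known. We show that the height fluctuation has exponent exactly $1/3$ throughout the region governed by the source, which occupies a positive fraction of the droplet. The joint limit law of the heights is obtained up to distance $t/(\log t)^C$ from the wall at time $t$. It is obtained at every macroscopic distance within the region if the islands created by the source have height at least $(\log t)^C$. The limit is the one-dimensional KPZ fixed point followed by a noiseless evolution, so that the surface at a single time records the history of a one-dimensional interface. The GUE Tracy--Widom, GOE$^2$ and $F_0$ distributions appear near the wall, and a transition from GUE to GOE takes place across the region.

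\vspace{3mm}\noindent
[Keywords: polynuclear growth; KPZ universality class; external source; longest chain; KPZ fixed point]
\end{abstract}

\section{Introduction}

A surface that grows by random deposition becomes rough, and the statistics of the roughness are expected to depend on little more than the dimension and the geometry \cite{KPZ}. In one dimension this expectation has been tested in great detail on the polynuclear growth (PNG) model. The height of a PNG droplet is the length of a longest increasing sequence of random points. Its fluctuation is of order $t^{1/3}$ and follows the GUE Tracy--Widom distribution \cite{BDJ,PS00}. Along the surface it is described by the Airy process \cite{PS02,Jo}, and in space and time by the KPZ fixed point and the directed landscape \cite{MQR,DOV,DV}.

External sources at the two edges of the droplet enrich this picture. Baik and Rains \cite{BR} found the distributions GOE$^2$ and $F_0$ at critical source strengths. Imamura and Sasamoto \cite{IS} computed the multi-point fluctuation. They showed that each source governs a macroscopic part of the surface, where the height is a Brownian motion in space. This part of the surface is a record of the random walk performed by the height of the edge.

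Much less is known for two-dimensional surfaces. The known solvable models belong to the anisotropic class and have Gaussian fluctuations \cite{BF}. The PNG height in two dimensions is the length of a longest chain in a three-dimensional random order. It satisfies a law of large numbers \cite{BW}, and its fluctuation is at most $t^{1/2}$ up to logarithms \cite{BB}. For rotationally invariant first-passage percolation the bound $t^{1/2-\varepsilon}$, with some small $\varepsilon>0$, was proved recently in the plane \cite{BSS} and then in all dimensions \cite{AB}. Simulations of two-dimensional surfaces indicate an exponent near $0.24$ \cite{PP}.

Here we ask what becomes of the edge region of \cite{IS} in two dimensions. An edge of the droplet is now a line, which we call the wall, and a source on it drives a one-dimensional PNG model. One may therefore hope to see the KPZ fixed point in place of the Brownian motion. The difficulty is that the signal from the wall has size $t^{1/3}$ and must cross a bulk that is not solvable. The bounds just quoted would allow the bulk to drown it.

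Our results are Theorems \ref{one} and \ref{multi}. They give the exact fluctuation exponent in the whole region governed by the source, and the multi-point limit law under a condition that loses only a power of $\log t$. To reach them we show in Section \ref{bulk} that the bulk contributes at most $t^{1/3}$ up to logarithms. That argument rests on an integration by parts for the Poisson process. It expresses the derivative of a two-point function through the place where two longest chains separate. The principle that diffusive spatial increments lead to the exponent $1/3$ is well known; see \cite{BaSh} for a recent discussion. We also use the straightness argument of Newman and Howard--Newman \cite{Ne,HN} and the comparison with stationary sources due to Cator and Groeneboom \cite{CG}.

One case is left open. For a source of fixed height, at a distance of order $t$ from the wall, we determine the exponent but not the limit law. We also do not determine the exponent of the bulk itself.

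Section \ref{model} defines the model and states the one-point results. Section \ref{mp} treats the multi-point fluctuation, using the bulk estimate proved in Section \ref{bulk}. The exponent for a fixed source is obtained in Section \ref{expo}, and Section \ref{concl} concludes.

\section{Model and One-point Height Fluctuation}\label{model}

Space-time is the octant $[0,\infty)^3$ with the coordinatewise order, and the time of a point $p$ is $p_1+p_2+p_3$. The droplet at a given time is thus a triangle. Fix an integer $k\ge1$ and $\gamma_\pm\in\{0,1\}$. Islands nucleate at the points of independent Poisson processes.
\begin{enumerate}
\item {\bf bulk}: Islands of height $1$ nucleate with intensity $\rho$ in the open octant.
\item {\bf wall}: Islands of height $k$ nucleate with intensity $k^{-2}$ on the face $p_3=0$.
\item {\bf corners}: Islands of height $k$ nucleate with intensities $\gamma_+/k$ and $\gamma_-/k$ on the $p_1$-axis and the $p_2$-axis.
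\end{enumerate}
An island born at $q$ is placed on top of the surface and spreads as a triangle, covering the points $p\ge q$. Where islands collide the higher one prevails. Hence $h(p)$ is the largest total height of a chain of nucleations $q^1\le q^2\le\dots\le p$.

For $p\le q$ let $T(p,q)$ be the length of a longest chain of bulk nucleations in the open box between $p$ and $q$. Its law depends only on the volume of the box. By \cite{BW} we can choose $\rho$ so that for large boxes $T(p,q)$ is asymptotic to
\begin{equation}
\mu(p,q)=3\big[(q_1-p_1)(q_2-p_2)(q_3-p_3)\big]^{1/3}.
\end{equation}
This choice and the wall intensity $k^{-2}$ are only normalizations, since other positive intensities reduce to them by rescaling the axes.

Let $W(v)$, $v\in[0,\infty)^2$, be the height of the one-dimensional PNG model with unit intensity and with sources $\gamma_\pm$ on the axes. Let $W^0(v,v')$ be the length of a longest chain between $v$ and $v'$ that does not use those sources. Splitting a chain where it leaves the wall gives
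\begin{equation}\label{split}
h(p)=\max_{0\le v\le(p_1,p_2)}\big\{kW(v/k)+T((v,0),p)\big\}.
\end{equation}
A maximizing $v$ is called an exit point. For $\gamma_\pm=0$ one has $W(v)\approx2\sqrt{v_1v_2}$, and \eqref{split} gives the limit shape
\begin{equation}
h(p)\approx\begin{cases}2\sqrt{p_1p_2}+p_3,& p_3\le\sqrt{p_1p_2},\\ 3(p_1p_2p_3)^{1/3},& p_3\ge\sqrt{p_1p_2}.\end{cases}
\end{equation}
The source governs the region $p_3<\sqrt{p_1p_2}$. When $\gamma_\pm=0$, the maps $(p_1,p_2,p_3)\mapsto(\lambda p_1,p_2/\lambda,p_3)$ preserve the model. They carry any point of this region to $(t,t,\zeta t)$ with $0\le\zeta<1$.

\begin{theorem}\label{one}
There is a constant $C_0$ for which the following hold as $t\to\infty$.

\noindent(i) Let $k=1$, $\gamma_\pm=0$, $0<\zeta<1$ and $h=h(t,t,\zeta t)$. For every $A$ and $\varepsilon>0$ and all large $t$,
\begin{align}
\P\big[|h-(2+\zeta)t|>t^{1/3}(\log t)^{C_0}\big]&\le t^{-A},\label{up}\\
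\inf_{m\in\R}\P\big[|h-m|>t^{1/3-\varepsilon}\big]&\ge1/20.\label{low}
\end{align}
In particular $\Var\,h=t^{2/3+o(1)}$.

\noindent(ii) Let $k=1$ and $0\le z\le t/(\log t)^{C_0}$. Then
\begin{equation}
\lim_{t\to\infty}\P\Big[\frac{h(t,t,z)-2t-z}{t^{1/3}}\le s\Big]=
\begin{cases}F_2(s),&\gamma_+=\gamma_-=0,\\ F_1(s)^2,&\gamma_+\ne\gamma_-,\\ F_0(s),&\gamma_+=\gamma_-=1.\end{cases}
\end{equation}
Here $F_2$ and $F_1$ are the GUE and GOE Tracy--Widom distributions and $F_0$ is the Baik--Rains distribution.

\noindent(iii) Let $k\ge(\log t)^{C_0}$, $k=o(t)$, $\gamma_\pm=0$ and $0<\zeta<1$. With $\mathcal A$ the Airy process,
\begin{equation}\label{cross}
\frac{h(t,t,\zeta t)-(2+\zeta)t}{k^{2/3}t^{1/3}}\ \Longrightarrow\ (1-\zeta)^{1/3}\max_{u\in\R}\Big\{\mathcal A(u)-\frac{u^2}{\zeta}\Big\}.
\end{equation}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item As $\zeta\to0$ the maximum in \eqref{cross} tends to $\mathcal A(0)$, with distribution $F_2$. At $\zeta=1$ its distribution is $F_1(2^{2/3}s)$ \cite{Jo,CQR}. In between it is the one-point law of the KPZ fixed point with parabolic initial data, which is a Fredholm determinant \cite{MQR}. So (iii) describes a transition from GUE at the wall to GOE at the far end of the region.
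\item With only the bound of \cite{BB} on the bulk, the proof below would need $z\ll t^{2/3}$ in (ii) and $k\gg t^{1/4}$ in (iii).
\end{enumerate}

Parts (ii) and (iii) follow from the theorem of the next section. Part (i) is proved in Section \ref{expo}.

\section{Multi-point Height Fluctuation}\label{mp}

Let $\LL(w,s';u,s)$, $s'<s$, be the directed landscape \cite{DOV}. Let $\bb$ be an independent two-sided Brownian motion with $\bb(0)=0$ and variance $2|w|$. Replace it by $-\infty$ on $w>0$ if $\gamma_+=0$, and on $w<0$ if $\gamma_-=0$. The KPZ fixed point started from $\bb$ is
\begin{equation}
\hh(u,s)=\sup_w\{\bb(w)+\LL(w,0;u,s)\}.
\end{equation}
For $0<\zeta<\tau$ we set
\begin{equation}\label{limit}
\HH(\xi,\tau,\zeta)=\max_{u\in\R}\Big\{\hh(u,\tau-\zeta)-\frac{(\xi-u)^2}{\zeta}\Big\},\qquad \HH(\xi,\tau,0)=\hh(\xi,\tau).
\end{equation}
The scales of the problem are $n=t/k$, $\sigma=kn^{1/3}$ and $r=kn^{2/3}$.

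\begin{theorem}\label{multi}
There is a constant $C_0$ with the following property. Let $k=k(t)\ge1$ with $k=o(t)$. For $j=1,\dots,m$ fix $\xi_j\in\R$ and $0\le\zeta_j<\tau_j$, and let $z_j=z_j(t)\ge0$ satisfy
\begin{equation}\label{cond}
z_j/t\to\zeta_j,\qquad z_j(\log t)^{C_0}\le k^2t.
\end{equation}
Then, jointly in $j$,
\begin{equation}
\frac{h(\tau_jt+r\xi_j,\ \tau_jt-r\xi_j,\ z_j)-2\tau_jt-z_j}{\sigma}\ \Longrightarrow\ \HH(\xi_j,\tau_j,\zeta_j).
\end{equation}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item The surface at one time corresponds to a fixed value of $2\tau+\zeta$. On it $\xi$ runs along the wall and $\zeta$ away from the wall. Different values of $\zeta$ read the one-dimensional interface $\hh$ at different times $\tau-\zeta$.
\item The law of $\hh(0,1)$ is $F_2$, $F_1^2$ or $F_0$ according to the corner sources \cite{BDJ,BR}, which gives Theorem \ref{one}(ii). For $\gamma_\pm=0$ the process $\hh(\cdot,s)$ has the law of $s^{1/3}\mathcal A(us^{-2/3})-u^2/s$. Inserting this in \eqref{limit} gives Theorem \ref{one}(iii).
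\end{enumerate}

We say that an event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-A})$ for every $A$, where $N$ is the size of the system. The letter $L$ stands for a fixed power of $\log N$, which may change from line to line. The bulk enters only through the following estimate, proved in Section \ref{bulk}.

\begin{proposition}\label{bulkprop}
W.o.p., for all $p\le q$ in $[0,N]^3$,
\begin{equation}
|T(p,q)-\mu(p,q)|\le L\,\big(1+\mu(p,q)\big)^{1/3}.
\end{equation}
\end{proposition}

For the wall put $v_n(u,s)=(sn+un^{2/3},sn-un^{2/3})$ and
\begin{align*}
\hh_n(u,s)&=n^{-1/3}\big(W(v_n(u,s))-2sn\big),\\
\LL_n(w,s';u,s)&=n^{-1/3}\big(W^0(v_n(w,s'),v_n(u,s))-2(s-s')n\big).
\end{align*}
We use three known facts.
\begin{itemize}
\item[(W1)] $\LL_n\Rightarrow\LL$, uniformly on compact subsets of $\{s'<s\}$ \cite{DV}. By the modulus of continuity in \cite{DOV}, $\hh$ is continuous for $s>0$, and $\LL(u,s';u,s)\to0$ locally uniformly as $s-s'\to0$.
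\item[(W2)] For $\gamma_\pm=1$ the increments of $W$ along horizontal and vertical lines are Poisson processes of rate one, and $\Var\,W(n,n)\le Cn^{2/3}$ \cite{CG}. Hence $\E W(v)=v_1+v_2$ and $\Var\,W(v)\le C(|v|^{2/3}+|v_1-v_2|)$ for $|v|\ge1$.
\item[(W3)] For $V=v_1v_2\ge1$ and $x\ge0$, $\P[|W^0(0,v)-2\sqrt V|>xV^{1/6}]\le Ce^{-cx}$ \cite{BDJ,LM,LMR}.
\end{itemize}

\begin{lemma}\label{wall}
(a) $\hh_n\Rightarrow\hh$ locally uniformly on $\R\times(0,\infty)$.

\noindent(b) For each $B$ there are tight random variables $M_n$ such that $\hh_n(u,s)\le M_n(1+|u|)^{3/2}$ whenever $v_n(u,s)\in[0,Bn]^2$.
\end{lemma}

\noindent{\bf Proof.}
(a) Fix $s$ and $v=v_n(u,s)$. Consider chains that follow the first axis beyond $Rn^{2/3}$. Raise the source on this axis to $\lambda=1+Rn^{-1/3}/(2s)$ and put the source $1/\lambda$ on the other axis. By scaling and (W2), the new height at $v$ is
\[
v_1+v_2+n^{1/3}\big(R^2/(4s)+O_{\P}(1+R)\big).
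\]
Each chain considered has gained at least $n^{1/3}(R^2/(2s)+o_{\P}(1))$ points. Its original length was therefore at most $v_1+v_2-n^{1/3}(R^2/(4s)-O_{\P}(1+R))$. By (W3) such chains lose to $W^0(0,v)$ with probability close to one when $R$ is large. The last optimal point at which to leave the axis is monotone in $u$, so this holds uniformly for bounded $u$. The second axis is treated in the same way.

Donsker's theorem for the sources and (W1) now give convergence at finitely many fixed times, locally uniformly in $u$ and jointly with $\LL_n$. For $s_1<s<s_2$ superadditivity gives
\[
\hh_n(u,s_1)+\LL_n(u,s_1;u,s)\le\hh_n(u,s)\le\hh_n(u,s_2)-\LL_n(u,s;u,s_2).
\]
Take $s_1,s_2$ on a grid of mesh $\varepsilon$, at distance between $\varepsilon$ and $2\varepsilon$ from $s$. Letting $n\to\infty$ and then $\varepsilon\to0$ proves (a).

(b) By monotonicity we may assume $\gamma_\pm=1$ and consider only integer points $v$. For an integer $j$ let $S_j$ be the set of those with $j\le(v_1-v_2)n^{-2/3}<j+1$. Put $v^+=(B'n+jn^{2/3},B'n)$ with $B'=3B+3$. By (W3), for $v\in S_j$ the event
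\[
W^0(v,v^+)\ge v_1^++v_2^+-v_1-v_2-Cn^{1/3}
\]
has probability at least $1/2$. Scan $S_j$ in the order of $v_1+v_2$, and stop at the first $v$ with $W(v)>v_1+v_2+(x+C)n^{1/3}$. The event that we stop at $v$ is independent of $W^0(v,v^+)$. So the probability of stopping is at most
\[
2\,\P\big[W(v^+)>v_1^++v_2^++xn^{1/3}\big]\le C(1+|j|)/x^2,
\]
by (W2). Choose $x=M(1+|j|)^{3/2}$ and sum over $j$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{multi}.}
We drop the index $j$, since the approximation below holds in probability for each $j$ on the same wall. Write the point $v$ in \eqref{split} as $kv_n(u,s)$. The bulk box then has sides $\alpha,\beta,z$, where
\[
\alpha=(\tau-s)t+r(\xi-u),\qquad\beta=(\tau-s)t-r(\xi-u).
\]
Put $D=\alpha+\beta+z-3(\alpha\beta z)^{1/3}$. The inequality of arithmetic and geometric means, in its quantitative form, gives
\begin{equation}\label{D}
D\ge c\,\frac{(\alpha-z)^2+(\beta-z)^2}{\alpha+\beta+z},\qquad\text{and hence}\qquad \alpha+\beta+z\le C(z+D).
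\end{equation}
By Proposition \ref{bulkprop} with $N=Ct$, the bulk passage time differs from $\alpha+\beta+z-D$ by at most $L(1+z+D)^{1/3}$. This is $o(\sigma+D)$, by \eqref{cond} with $C_0$ large and because $\sigma^3=k^2t\ge t$. Thus, w.o.p.,
\begin{equation}\label{var}
\frac{h-2\tau t-z}{\sigma}=\max_{u,s}\Big\{\hh_n(u,s)-(1+o(1))\frac D\sigma\Big\}+o(1),
\end{equation}
with errors that are uniform in $(u,s)$.

The choice $u=\xi$, $s=\tau-z/t$ has $D=0$, so the maximum is bounded below in probability. Since $r^2=t\sigma$, \eqref{D} gives
\[
D/\sigma\ge c\big((u-\xi)^2+n^{2/3}(\tau-s-z/t)^2\big).
\]
By Lemma \ref{wall}(b), at a maximizer $u$ and $D/\sigma$ are tight and $s\to\tau-\zeta$ in probability.

Let $\zeta>0$. For bounded $u$ and $a=(\tau-s)t=z(1+o(1))$, Taylor expansion gives
\[
D=\big[2a+z-3(a^2z)^{1/3}\big]+\sigma\Big(\frac{(\xi-u)^2}{\zeta}+o(1)\Big).
\]
The bracket is nonnegative and vanishes at $a=z$. So by Lemma \ref{wall}(a) the maximum in \eqref{var} converges to \eqref{limit}.

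Let $\zeta=0$. Then $\alpha+\beta+z=o(t)$ at the maximizer, and \eqref{D} forces $u\to\xi$. The limit is $\hh(\xi,\tau)$. \qed

\section{Fluctuation in the Bulk}\label{bulk}

In this section $\eta$ is the bulk Poisson process, extended to $\R^3$. We write $\one=(1,1,1)$ and $\bar p=(p_1+p_2+p_3)/3$, and set $T(p,q)=-\infty$ unless $p\le q$. A geodesic from $p$ to $q$ is the polygonal line through $p$, a longest chain, and $q$. We have $T(p,y)+T(y,q)\le T(p,q)$ for every $y$. If $y$ lies on a geodesic, the two sides differ by at most one.

\subsection{An integration by parts formula}

Fix $m\ge1$ and $\lambda\in\R^3$ with $\sum_i\lambda_i=0$ and $\max_i|\lambda_i|=1$. For $0\le s\le1$ put
\[
b=m\one,\qquad a=a(s)=(me^{s\lambda_i})_{i=1,2,3},\qquad X=T(0,a)-T(0,b).
\]
The point $a$ moves along the divergence-free vector field $(\lambda_iz_i)_i$. Adding a point $z$ to $\eta$ raises $T(0,a)$ by $f(z)$ and $T(0,b)$ by $g(z)$, where
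\[
f(z)=1\{T(0,z)+T(z,a)=T(0,a)\},\qquad g(z)=1\{T(0,z)+T(z,b)=T(0,b)\}.
\]
These functions are piecewise constant and supported in the two boxes. They jump only across the planes $\{z_i=c\}$, where $c$ is $0$, $a_i$, $b_i$ or the $i$-th coordinate of a point of $\eta$ in one of the boxes. Superscripts $+$ and $-$ denote limits from above and below such a plane. For a function $\varphi$ on the planes we write
\[
I[\varphi]=\sum_i\sum_c\lambda_ic\int_{\{z_i=c\}}\varphi\,dS,\qquad\text{and we put}\qquad\Omega=I[f^+g^--f^-g^+].
\]

\begin{lemma}\label{ibp}
Let $\psi$ be bounded and $\Delta\psi(x)=\psi(x+1)-2\psi(x)+\psi(x-1)$. The function $s\mapsto\E\psi(X)$ is Lipschitz, and for $0<s<1$
\begin{equation}
\frac d{ds}\E\psi(X)=\frac\rho2\,\E\big[\Delta\psi(X)\,\Omega\big].
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Only the directions with $\lambda_i\ne0$ contribute, and for these $a_i\ne b_i$. For $z$ on one of the planes let $F^\pm$ and $G^\pm$ be the values of $T(0,a)$ and $T(0,b)$ after a point is added at $z^\pm$. Put
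\[
J=\frac12\sum_{G\in\{G^+,G^-\}}\big(\psi(F^+-G)-\psi(F^--G)\big).
\]
When $s$ increases by $ds$, the face $z_i=a_i$ of the first box moves by $\lambda_ia_i\,ds$. The swept region contains two points of $\eta$ with probability $O(ds^2)$. Hence the derivative equals $-\rho$ times the expected contribution of the planes $z_i=a_i$ to $I[J]$.

The other planes contribute nothing to $\E I[J]$. For $z_i=0$ the weight vanishes, and for $z_i=b_i$ we have $J=0$. For the planes through points $q\in\eta$, the Mecke formula \cite{LP} turns the contribution into an integral over pairs $(q,z)$ with $q_i=z_i$. There $J$ compares the configuration with $z$ just above $q$ to the one with $z$ just below $q$. Exchanging $q$ and $z$ exchanges these two configurations, so it reverses the sign of $J$, and it preserves the weight $\lambda_iz_i$. The integral is therefore zero, and
\[
\frac d{ds}\E\psi(X)=-\rho\,\E I[J].
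\]

Since $f$ and $g$ take the values $0$ and $1$,
\[
J=(f^+-f^-)\Big(\psi(X+1)-\psi(X)-\frac{g^++g^-}2\,\Delta\psi(X)\Big).
\]
The divergence theorem gives $I[f^+-f^-]=0$ and $I[f^+g^+-f^-g^-]=0$. Finally
\[
(f^+-f^-)(g^++g^-)=(f^+g^+-f^-g^-)+(f^+g^--f^-g^+),
\]
so $I[J]=-\frac12\Delta\psi(X)\,\Omega$. \qed

\subsection{The place where two geodesics separate}

We show that $\Omega$ comes from a region of logarithmic size. Throughout, $1\le m\le N$.

The results of Bollob\'as and Brightwell \cite{BB} give the following for a box of large volume $V$:
\begin{gather*}
0\le3V^{1/3}-\E T\le CV^{1/6}(\log V)^{3/2},\\
\P\big[|T-\E T|>CxV^{1/6}\log V\big]\le4x^2e^{-x^2}\qquad(2<x<V^{1/6}/\log\log V).
\end{gather*}
Let $L_0$ be a sufficiently large power of $\log N$ and $\ell=L_0^3$. Let $\G$ be the event that in the cube $[-3N,3N]^3$
\begin{itemize}
\item[(G1)] $|T(p,q)-\mu(p,q)|\le L_0(1+|q-p|)^{1/2}$ for all $p\le q$;
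\item[(G2)] every unit cube contains at most $L_0$ points;
\item[(G3)] there is no chain of $\lceil(\log N)^4\rceil$ points all of whose steps $w$ satisfy $|w|\le6\ell$ and $w_1w_2w_3\le1/\ell$.
\end{itemize}
Then $\P[\G^c]\le e^{-(\log N)^3}$ for large $N$. For (G1), take $x=(\log N)^2$, and bound $T$ by the number of points when $V\le(\log N)^{13}$. Then use a union bound over a grid of mesh $N^{-10}$ and the monotonicity of $T$ in the box. Property (G2) is a Poisson tail bound. For (G3), the steps in question fill a volume $O(\ell^{-1}\log^2\ell)=o(1)$, so a first moment bound applies.

\begin{lemma}\label{straight}
On $\G$, let $e\in\{a,b\}$ with $\bar e\ge\ell$. Parametrize a geodesic from $0$ to $e$ by $\bar p$, and bisect $[0,\bar e]$ repeatedly into pieces of length in $[\ell,2\ell)$. Then every piece contains two consecutive points of the chain whose box has volume at least $1/\ell$. In particular all steps of the geodesic have length at most $C\ell$.
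\end{lemma}

\noindent{\bf Proof.}
Let $p,q$ be the ends of a part of duration $2d$ and let $y$ be the point at half time. By (G1),
\[
\mu(p,q)-\mu(p,y)-\mu(y,q)\le CL_0d^{1/2}.
\]
Suppose the direction of $q-p$ lies in a fixed compact subset of the open octant. By concavity of $\mu$, the left side is then at least $c|y-(p+q)/2|^2/d$. So the mean velocity of each half differs from that of the whole by at most $CL_0^{1/2}d^{-1/4}$. Summed over dyadic $d\ge\ell$, these changes are $O(L_0^{-1/4})$.

By induction all pieces have nearly the direction of $e$. By (G1) each contains at least $c\ell$ points of the chain, and (G3) finishes the proof. \qed

\begin{lemma}\label{omega}
Let $1\le\psi\le3e^{(\log N)^2}$. For large $N$ and $0<s<1$,
\begin{equation}
\E\big[\psi(X)|\Omega|\big]\le mL\,\E\psi(X).
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Call a generic point $z$ on one of the planes with $c>0$ a separating point if $f^+g^-\ne f^-g^+$ there. Then $|\Omega|$ is at most $3m$ times the area of the set of separating points.

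Across a plane, either only $T(0,\cdot)$ changes, or only $T(\cdot,a)$ and $T(\cdot,b)$ can change. If $T(0,\cdot)$ increases, then $f^-=g^-=0$ and $z$ is not separating. Otherwise $f^+\le f^-$ and $g^+\le g^-$. So at a separating point $f^-=g^-=1$ and $f^+\ne g^+$. Exchanging the roles of $a$ and $b$ if necessary, we have
\begin{equation}\label{drop}
T(z^+,a)=T(z^-,a),\qquad T(z^+,b)<T(z^-,b).
\end{equation}

Let $c_0$, $c_a$ and $c_b$ be longest chains from $0$ to $z^-$, from $z^+$ to $a$ and from $z^-$ to $b$. Then $c_0\cup c_a$ and $c_0\cup c_b$ are longest chains from $0$ to $a$ and to $b$. Moreover $c_a$ and $c_b$ are disjoint. Indeed, exchanging their tails at a common point would give chains from $z^+$ to $b$ and from $z^-$ to $a$ of total length $|c_a|+|c_b|$, contrary to \eqref{drop}.

By \eqref{drop}, the plane of $z$ passes through the first point of $c_b$, or through $b$ if $c_b$ is empty. On $\G$ this point is within $C\ell$ of $z$, by Lemma \ref{straight} (or trivially if $m\le C\ell$). By (G2), the separating points in any unit cube thus have area at most $L$. It remains to count the unit cubes that contain separating points.

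The points of $\eta$ that lie on every longest chain from $0$ to $a$, and also on every longest chain from $0$ to $b$, form a chain. Let $y(\eta)$ be its last point, when it is not empty. Let $z$ be separating with $\bar z\ge10\ell$. On $\G$, Lemma \ref{straight} gives two consecutive points of $c_0$, within $C\ell$ of $z$, whose box has volume at least $1/\ell$.

Add a point $z'$ anywhere in this box. Both passage times increase by one. So $X$ is unchanged, and $z'$ lies on all the new longest chains to $a$ and to $b$. Two of these chains are $c_0\cup\{z'\}\cup c_a$ and $c_0\cup\{z'\}\cup c_b$. Since $c_a\cap c_b=\emptyset$, it follows that
\[
z'\le y(\eta\cup\{z'\})\le z.
\]

Let $U$ be the set of $z'$ with $f(z')=g(z')=1$ and $|y(\eta\cup\{z'\})-z'|\le C\ell$. We have shown that each unit cube with such a separating point has a subset of $U$ of volume $1/\ell$ within distance $C\ell$. At most $L$ unit cubes meet the part $\bar z<10\ell$ of the octant. Therefore
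\[
|\Omega|\le mL\,(1+\mathrm{vol}\,U)\qquad\text{on }\G.
\]
Adding a point of $U$ does not change $X$, so the Mecke formula gives
\[
\rho\,\E\big[\psi(X)\,\mathrm{vol}\,U\big]\le\E\Big[\psi(X)\,\#\{z'\in\eta:|z'-y(\eta)|\le C\ell\}\Big].
\]
On $\G$ the count is at most $L$. Off $\G$, both the count and $|\Omega|$ are at most $CN^3$ times one plus the number of points in $[-3N,3N]^3$. By the Cauchy--Schwarz inequality and the bound on $\P[\G^c]$, the event $\G^c$ contributes $o(1)$ to both expectations. \qed

\begin{proposition}\label{incr}
Let $1\le m\le N$ and $a\in[m/2,2m]^3$ with $a_1a_2a_3=m^3$. Then w.o.p., uniformly in $m$ and $a$,
\begin{equation}
|T(0,a)-T(0,m\one)|\le L\,(1+|a-m\one|)^{1/2}.
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
Write $a=a(s_0)$ with $s_0<1$ and $ms_0\le C|a-m\one|$. Put $K=(\log N)^2$. Choose an even function $\phi$ with $0=\phi(0)\le\phi\le K+1$, with $|\phi'|,|\phi''|\le C$, and with $\phi(x)\ge K$ for $|x|\ge K+2$.

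For $0<\theta\le1$ the function $\psi(x)=e^{\phi(\theta x)}$ satisfies $|\Delta\psi|\le C\theta^2\psi$. Lemmas \ref{ibp} and \ref{omega} give
\[
\frac d{ds}\E\psi(X)\le\theta^2mL\,\E\psi(X),
\]
and $X=0$ at $s=0$. With $\theta=(1+mLs_0)^{-1/2}$ we get $\E\psi(X)\le e$ at $s=s_0$. Hence $|X|\ge(K+2)/\theta$ has probability at most $e^{1-K}$. \qed

\subsection{Proof of Proposition \ref{bulkprop}}

W.o.p.\ no slab of width $N^{-9}$ parallel to a face of $[-3N,3N]^3$ contains more than $\log N$ points of that cube. Estimates that hold w.o.p.\ for fixed endpoints therefore hold simultaneously for all endpoints, by a union bound over a grid and at the cost of an additive $L$.

\medskip\noindent{\bf $\bullet$ Shape of the profile.}
We claim that w.o.p., for all $y\ge0$ with $0<\bar y\le N$ and with $d=|y-\bar y\one|$,
\begin{equation}\label{profile}
T(0,y)\le T(0,\bar y\one)+L(1+d)^{1/2}-c\,d^2/\bar y.
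\end{equation}
Put $m'=(y_1y_2y_3)^{1/3}$, so that $\bar y-m'\ge cd^2/\bar y$. If $d>\bar y/10$ or $\bar y\le2$, the claim follows from (G1). Otherwise $\bar y-m'\le Cd$. Proposition \ref{incr} gives $T(0,y)\le T(0,m'\one)+L(1+d)^{1/2}$. Superadditivity and (G1) give
\[
T(0,m'\one)\le T(0,\bar y\one)-3(\bar y-m')+L(1+d)^{1/2}.
\]
This proves \eqref{profile}.

Let $y$ lie on a geodesic from $0$ to $m\one$, with $1\le m\le N$. Apply \eqref{profile} at $0$, and its reflection at $m\one$, to obtain
\begin{equation}\label{both}
T(0,m\one)\le T(0,\bar y\one)+T(\bar y\one,m\one)+L(1+d)^{1/2}-c\,d^2/m.
\end{equation}
The first two terms on the right add up to at most $T(0,m\one)$. So w.o.p.\ every such geodesic stays within distance $R=Lm^{2/3}$ of the diagonal. Taking $\bar y=m/2$ and maximizing over $d$, we also get w.o.p.
\begin{equation}\label{add}
T(0,m\one)\le T(0,\tfrac m2\one)+T(\tfrac m2\one,m\one)+Lm^{1/3}.
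\end{equation}

\medskip\noindent{\bf $\bullet$ Concentration.}
If $30R>m$, then $m\le L$ and (G1) gives $|T(0,m\one)-3m|\le L$. Otherwise choose $p$ close to $m\one$, at distance $3R$ from the diagonal, with $p_1p_2p_3=m^3$. By Proposition \ref{incr} and its reflection through $p/2$, w.o.p.\ both $T(0,m\one)$ and $T(p-m\one,p)$ are within $LR^{1/2}$ of $T(0,p)$.

W.o.p.\ these two passage times are unchanged if only the points within distance $R$ of the respective diagonals are used. The two tubes are disjoint, so the restricted passage times are independent and identically distributed. As they differ by at most $Lm^{1/3}$ w.o.p., each is w.o.p.\ within $Lm^{1/3}$ of its median. Since $\E T(0,m\one)^2\le CN^6$, the median is within $Lm^{1/3}$ of $e(m)=\E T(0,m\one)$. Thus w.o.p.
\begin{equation}\label{conc}
|T(0,m\one)-e(m)|\le Lm^{1/3}.
\end{equation}

\medskip\noindent{\bf $\bullet$ The mean.}
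Taking expectations in \eqref{add}, with $N$ equal to the side of the box, gives $e(2m)\le2e(m)+Cm^{1/3}(\log m)^C$ for $m\ge2$. Iterating, and using $e(m)/m\to3$, we find
\[
3\le\frac{e(m)}m+C\sum_{j\ge0}\frac{(\log2^jm)^C}{(2^jm)^{2/3}}.
\]
Superadditivity gives $e(m)\le3m$. So $|e(m)-3m|\le Lm^{1/3}$ for $1\le m\le N$.

The law of $T(p,q)$ depends only on the volume of the box. Hence \eqref{conc} proves the proposition for a fixed box of volume at least one. A smaller box contains at most $L$ points w.o.p. The union bound over the grid completes the proof. \qed

\section{The Exponent for a Fixed Source}\label{expo}

We prove Theorem \ref{one}(i). Here $k=1$, $\gamma_\pm=0$, $p=(t,t,\zeta t)$ and $N=t$.

\subsection{Upper bound}

By (W3) and a union bound, w.o.p.\ $|W(v)-2\sqrt{v_1v_2}|\le Lt^{1/3}$ on $[0,t]^2$. Use Proposition \ref{bulkprop}, the inequality $2\sqrt{v_1v_2}\le v_1+v_2$, and the quantity $D$ of \eqref{D} with $\alpha=t-v_1$, $\beta=t-v_2$, $z=\zeta t$. The expression maximized in \eqref{split} is then at most
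\[
(2+\zeta)t-D+Lt^{1/3}.
\]
At $v^0=(1-\zeta)(t,t)$ it is at least $(2+\zeta)t-Lt^{1/3}$. This proves \eqref{up}.

It also shows that $D\le Lt^{1/3}$ at every exit point. By \eqref{D}, w.o.p.\ all exit points lie in the square of side $Lt^{2/3}$ centered at $v^0$.

\subsection{Lower bound}

We use the local central limit theorem of Cator and Pimentel \cite{CP}. For $0<\kappa<2/3$, the process
\begin{equation}\label{clt}
u\mapsto n^{-\kappa/2}\big(W^0(0,(n+un^\kappa,n))-W^0(0,(n,n))-un^\kappa\big)
\end{equation}
converges to a standard Brownian motion as $n\to\infty$.

Choose $\kappa\in(0,2/3)$ with $\kappa/2>1/3-\varepsilon$ and put $\delta=t^\kappa$. For a point $w$ of the wall, let $h_w$ be the height at $p$ computed only from the nucleations $q\ge(w,0)$. Take $w=(\delta,0)$ and $w'=(\delta',\delta')$, where $(t-\delta')^2=t(t-\delta)$. By the symmetries of the model, $h_w$ and $h_{w'}$ have the same law. We have $h\ge W^0(0,w')+h_{w'}$ and $2\delta'\ge\delta$. So by (W3), with probability tending to one,
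\begin{equation}\label{a}
h_{w'}\le h-\delta+\tfrac14\sqrt\delta.
\end{equation}

Let $v^*$ be an exit point for $h$, and let $v'$ be the upper left corner of the square found above. W.o.p.\ $v'$ lies above and to the left of $v^*$. Planar paths from $0$ to $v^*$ and from $w$ to $v'$ must then cross, and therefore
\[
h-h_w\le W^0(0,v^*)-W^0(w,v^*)\le W^0(0,v')-W^0(w,v').
\]
By reflection and scaling, the right side is distributed as $W^0(0,(n+\delta'',n))-W^0(0,(n,n))$, with
\[
n\sim(1-\zeta)t,\qquad\delta''=\delta\big(1+O(Lt^{-1/3})\big)=\delta+o(\sqrt\delta).
\]
By \eqref{clt}, with probability at least $0.15$ for large $t$,
\begin{equation}\label{b}
h_w\ge h-\delta+\sqrt\delta.
\end{equation}

Suppose that $|h-m|\le\frac14\sqrt\delta$ with probability at least $0.95$ for some $m$. By \eqref{a}, $h_{w'}\le m-\delta+\frac12\sqrt\delta$ with probability at least $0.95-o(1)$. By \eqref{b}, $h_w\ge m-\delta+\frac34\sqrt\delta$ with probability at least $0.1$. This contradicts the equality of the two laws when $t$ is large, and \eqref{low} follows.

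The statement on the variance follows from \eqref{up} and \eqref{low}, since $h$ is at most the number of nucleations below $p$. \qed

\section{Conclusion}\label{concl}

We have considered the two-dimensional PNG model with a source on one wall. In the region governed by the source the fluctuation exponent is $1/3$. Under condition \eqref{cond} the fluctuation converges to the field \eqref{limit}, which is built from the one-dimensional KPZ fixed point at all times. This field plays the role that the Brownian motion plays near the edges in one dimension. It reduces to the GUE, GOE$^2$ and $F_0$ distributions at the wall, and without corner sources it passes from GUE to GOE across the region.

The logarithm in \eqref{cond} comes only from Proposition \ref{bulkprop}. The numerical value of the bulk exponent suggests that the bulk fluctuation is in fact $o(t^{1/3})$, and hence that Theorem \ref{multi} holds for $k=1$ in the whole region. This is not proved here.

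\end{document}
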